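# The fine-particle limit of the Vlasov–Navier–Stokes system for large, ill-prepared data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the inhomogeneous incompressible Navier–Stokes equations as the high-friction limit of the Vlasov–Navier–Stokes system, without smallness or well-preparedness assumptions. On $\mathbb T^2$ the result is global in time and allows rough data. On $\mathbb T^2$ and $\mathbb T^3$, for data smooth in $x$, every weak solution converges at the optimal rate $O(\varepsilon)$ for as long as the limit solution is smooth. The rate is uniform in time if that solution is global. The limit starts from a weighted projection of the mixed velocity of the two phases, reached through an explicit initial layer.

## 1. Introduction

### 1.1 The problem and previous results

Let $d\in\{2,3\}$, $\mathbb T^d=\mathbb R^d/\mathbb Z^d$ and $0<\varepsilon\le1$. In the *fine-particle regime* the Vlasov–Navier–Stokes system is

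$$
\begin{cases}
\partial_tf_\varepsilon+v\cdot\nabla_xf_\varepsilon+\varepsilon^{-1}\operatorname{div}_v\big((u_\varepsilon-v)f_\varepsilon\big)=0,\\
\partial_tu_\varepsilon+u_\varepsilon\cdot\nabla u_\varepsilon-\Delta u_\varepsilon+\nabla\pi_\varepsilon=F_\varepsilon:=\varepsilon^{-1}(j_\varepsilon-\rho_\varepsilon u_\varepsilon),\qquad \operatorname{div}u_\varepsilon=0,
\end{cases}\tag{VNS}
$$

where $\rho_\varepsilon=\int f_\varepsilon\,dv$ and $j_\varepsilon=\int vf_\varepsilon\,dv$. Formally, $u_\varepsilon\to U$ and $f_\varepsilon\to\rho\,\delta_{v=U}$ as $\varepsilon\to0$, where

$$
\partial_t\rho+U\cdot\nabla\rho=0,\qquad (1+\rho)(\partial_tU+U\cdot\nabla U)-\Delta U+\nabla P=0,\qquad\operatorname{div}U=0.\tag{INS}
$$

To my knowledge, the best result on this limit is that of Han-Kwan and Michel [14]. On $\mathbb T^3$ they prove convergence for a short time under two restrictions:

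$$
\|f_0^\varepsilon\|_{L^1_vL^\infty_x}\ll1,\qquad \iint|v-u_0^\varepsilon|^rf_0^\varepsilon\le C\varepsilon^{r-1}\quad\text{for some }r>3.\tag{1.1}
$$

They reach arbitrary times if the modulated energy and $\|u_0^\varepsilon\|_{\dot H^{1/2}}$ are also small. They treat general data in the light-particle regimes and point out that they cannot do so in this one. No fixed function $f_0\ne0$ satisfies (1.1).

Other results concern different equations or scalings. With a Fokker–Planck term, the fine-particle limit is due to Goudon, Jabin and Vasseur [13]. For that model, Fang, Li, Qi and Wen [12] recently obtained pointwise rates up to $\sqrt\varepsilon$, for well-prepared data on finite time intervals. Li and Wen [21] treat large data with a Fokker–Planck term in the light-particle regime. Höfer [18] treats a steady Stokes fluid.

We remove both restrictions in (1.1).

### 1.2 Results

Write $\langle v\rangle=(1+|v|^2)^{1/2}$. Our standing assumption is:

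**(H)** $u_0\in L^p(\mathbb T^d)$ is divergence free, for some $p\in(d,4]$. Moreover $0\le f_0(x,v)\le G(v)$, where $\int\langle v\rangle^4G\,dv<\infty$ and $\langle v\rangle^qG$ is bounded for some $q>d+1$.

A *weak solution* of (VNS) is a distributional solution with $u\in C_wL^2\cap L^2_{\rm loc}H^1$ and $0\le f\in L^\infty_{\rm loc}(L^1\cap L^\infty)$ that satisfies $E(t)+\int_0^tD\le E(0)$, where

$$
E=\tfrac12\|u\|_2^2+\tfrac12\iint|v|^2f,\qquad D=\|\nabla u\|_2^2+\varepsilon^{-1}\iint|v-u|^2f .
$$

Global weak solutions exist [3, 15]. Let $\rho_0,j_0$ be the moments of $f_0$. The mean velocity and the modulated energy are

$$
v_\infty=\frac{\int(u_0+j_0)}{1+\int\rho_0},\qquad \mathcal E=\tfrac12\|u-v_\infty\|_2^2+\tfrac12\iint|v-v_\infty|^2f .
$$

Let $\mathbb P$ be the Leray projector. On divergence-free $L^2$ fields, the operator $\mathcal Bw=\mathbb P((1+\rho_0)w)$ is bounded and self-adjoint, with $\mathcal B\ge1$. Define

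$$
U_0=\mathcal B^{-1}\mathbb P(u_0+j_0),\qquad \varphi(s)=e^{-s\mathcal B}(u_0-U_0).\tag{1.2}
$$

Thus $U_0$ is the orthogonal projection, in $L^2((1+\rho_0)dx)$, of the *mixed velocity* $(u_0+j_0)/(1+\rho_0)$ onto divergence-free fields. In general $U_0\neq u_0$.

**Theorem 1 (two dimensions, general data).** *Let $d=2$ and assume (H). There are $\varepsilon_0,\kappa>0$ such that every weak solution with $\varepsilon\le\varepsilon_0$ satisfies*

$$
\|\rho_\varepsilon(t)\|_\infty\le2\|G\|_1,\qquad \mathcal E(t)\le e^{-\kappa t}\mathcal E(0)\qquad(t\ge0).\tag{1.3}
$$

*Every sequence $\varepsilon\to0$ has a subsequence along which*

$$
\sup_{t\ge0}\|u_\varepsilon(t)-U(t)-\varphi(t/\varepsilon)\|_2\to0 .
$$

*For each $t>0$, also $\rho_\varepsilon(t)\to\rho(t)$ in $L^r$ for all $r<\infty$, and $f_\varepsilon(t)\rightharpoonup\rho(t)\delta_{v=U(t)}$ as measures. Here $(\rho,U)$ is a global weak solution of (INS) with data $(\rho_0,U_0)$. It satisfies the energy inequality and $U\in C([0,\infty);L^2)$.*

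**Theorem 2 (two and three dimensions, optimal rate).** *Let $u_0$ be smooth and divergence free. Let $f_0\ge0$ satisfy $|\partial_x^\alpha f_0|\le C_\alpha\langle v\rangle^{-q}$ for all $\alpha$, with some $q>d+4$. Suppose (INS) has a smooth solution with data $(\rho_0,U_0)$ on $I$, where $I=[0,T_*]$ or $I=[0,\infty)$.*

*Then there are $\varepsilon_0,C,\kappa>0$ such that every weak solution with $\varepsilon\le\varepsilon_0$ is regular on $I$ in the sense of Lemma 1, satisfies (1.3) there, and obeys, for all $t\in I$,*

$$
\|u_\varepsilon(t)-U(t)-\varphi(t/\varepsilon)\|_2\le C\varepsilon e^{-\kappa t},\qquad W_2(\rho_\varepsilon(t),\rho(t))\le C\varepsilon,
$$

$$
W_2\big(f_\varepsilon(t),\rho(t)\delta_{v=U(t)}\big)\le C\big(\varepsilon+e^{-t/2\varepsilon}\big).
$$

*The rate is optimal. If $\rho(\partial_tU+U\cdot\nabla U)\not\equiv0$ on $(t_1,t_2)\subset I$, then*

$$
\liminf_{\varepsilon\to0}\ \varepsilon^{-1}\sup_{t_1<t<t_2}\Big(\|u_\varepsilon-U\|_2+W_2(f_\varepsilon,\rho\,\delta_{v=U})\Big)>0.\tag{1.4}
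$$

Here $W_2$ is the quadratic Wasserstein distance. Smooth solutions of (INS) exist locally in time, and globally if $d=2$ [5, 19].

The same method covers the rough, $\varepsilon$-dependent data of [14]. It needs no smallness of the density, and a weaker preparation than (1.1).

**Theorem 3.** *Let $d=3$. Let $(u_0^\varepsilon,f_0^\varepsilon)$ satisfy (H) with majorants $G^\varepsilon$, and suppose*

$$
\|u_0^\varepsilon\|_{H^1}+\int\langle v\rangle^4G^\varepsilon+\varepsilon^{-1}\iint|v-u_0^\varepsilon|^2f_0^\varepsilon\le M .
$$

*There is $T=T(M)>0$ such that, along a subsequence, $u_\varepsilon\to U$ in $C([0,T];L^2)$ and $f_\varepsilon(t)\rightharpoonup\rho(t)\delta_{v=U(t)}$ for $t\le T$, where $(\rho,U)$ is a weak solution of (INS). If $\mathcal E(0)\le c(M)$, this holds for every $T$.*

The subsequence in Theorem 1 is needed only because we do not prove uniqueness for (INS) with $L^2$ data on the torus; on the plane this is known [17].

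Estimate (1.3) also bears on large-time behaviour. For large data on $\mathbb T^2$, Danchin and Shou [7] prove algebraic decay, and exponential decay when $f_0$ is small. Here $f_0$ may be large, but $\varepsilon_0$ depends on the data.

### 1.3 Method and credits

The starting point is the work of Li, Shou and Zhang [22] on a compressible two-fluid model with small data. They pass to an *effective mixed velocity*, whose equation has no singular drag term, and they estimate the relative velocity from its own damped equation. In our setting the first idea is the identity

$$
\partial_t(u+j_\varepsilon)+\operatorname{div}\Big(u\otimes u+\int v\otimes v\,f\,dv\Big)-\Delta u+\nabla\pi=0.\tag{1.5}
$$

It selects the datum (1.2) and carries us across the initial layer. The second idea becomes Lemma 5.

For large data, the obstacle is a bound on $\rho_\varepsilon$. The usual argument [14, 16] needs $\int\|\nabla u\|_\infty dt$ to be small. Lemma 3 shows that, by incompressibility, it suffices to have a quantity no larger than $\varepsilon\int\|\nabla u\|_\infty^2dt$ small. The cancellation behind this is Maxey's observation [24] that inertial clustering is quadratic in $\nabla u$. The Riccati equation we use also comes from the physics literature [11].

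Treating each initial velocity as a separate phase is the multiphase viewpoint [2, 20]. Differentiating $D$ in time comes from [6, 23], the time weight from [25], the modulated energy from [4], and the use of maximal functions from [9, 15].

## 2. Preliminaries

We drop the index $\varepsilon$ on $u,f,F$. Set

$$
\sigma=\tfrac12-\tfrac d{2p}>0,\qquad S=e^{\varepsilon\Delta},\qquad k(t)=\varepsilon^{-1}e^{-t/\varepsilon}\mathbf 1_{t>0}.
$$

For $0<t\le1$ we use the $L^r$–$L^{r'}$ heat estimates, in particular

$$
\|\nabla e^{t\Delta}\mathbb Pg\|_\infty\le Ct^{\sigma-1}\|g\|_p,\qquad \|e^{t\Delta}\mathbb P\operatorname{div}g\|_p\le Ct^{\sigma-1}\|g\|_{p/2}.\tag{2.1}
$$

Particles are labelled by $(x,v)$, with the measure $dm=f_0\,dx\,dv$. We write $[\zeta]_r=\|\zeta\|_{L^r(m)}$. The characteristics, lifted to $\mathbb R^d$, solve

$$
X'=V,\qquad V'=a:=\varepsilon^{-1}(u(t,X)-V),\qquad (X,V)(0)=(x,v).
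$$

**Lemma 1.** *Assume (H) and fix $\varepsilon$. For every weak solution there is $T_\varepsilon\in(0,\infty]$ with the following properties.*

* *$u\in C([0,T_\varepsilon);L^p)\cap L^1_{\rm loc}([0,T_\varepsilon);C^1)$.*
* *$\partial_tu,\nabla^2u\in L^2_{\rm loc}((0,T_\varepsilon);L^2)$, and this holds up to $t=0$ if $u_0\in H^1$.*
* *On $[0,T_\varepsilon)$, $f(t)=(X,V)(t)_\#m$ and $E'=-D$.*
* *If $T_\varepsilon<\infty$, then $\|u(t)\|_p$ is unbounded as $t\uparrow T_\varepsilon$.*

*Proof.* The argument is standard (compare [16]). We work on a bounded time interval, and constants may depend on $\varepsilon$. By DiPerna–Lions theory [10], $f$ is the limit of the solutions of the Vlasov equation with mollified $u$. This justifies the usual estimates for $M_n=\iint|v|^nf$ and $l<n$:

$$
\Big\|\int|v|^lf\,dv\Big\|_{\frac{n+d}{l+d}}\le CM_n^{\frac{l+d}{n+d}},\qquad M_n(t)^{\frac1{n+d}}\le M_n(0)^{\frac1{n+d}}+C\int_0^t\|u\|_{n+d}.
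$$

We first show $u\in L^1L^\infty$. Let $d=3$. Since $u\in L^2L^6$, $M_3$ is bounded, so $F$ and $u\cdot\nabla u$ lie in $L^1L^{3/2}$. Duhamel's formula gives $u\in L^1L^7$. Hence $M_4$ is bounded and $F\in L^1L^{5/3}$, so the contributions of $u_0$ and $F$ to Duhamel's formula lie in $L^1L^\infty$. The product law $H^1\cdot H^1\subset B^{1/2}_{2,1}$ and parabolic regularity [1] put the nonlinear contribution in $L^1B^{3/2}_{2,1}\subset L^1L^\infty$. If $d=2$, then $M_4$ is bounded at once, and $F,u\cdot\nabla u\in L^1L^{3/2}$ suffices.

It follows that $|e^{t/\varepsilon}V-v|\le C$ along the regularized characteristics, so $f\le C\langle v\rangle^{-q}$. Thus $\rho_\varepsilon$ and $j_\varepsilon$ are bounded, and $F\in L^2L^6$. Subtracting the kinetic energy identity from the energy inequality shows that $u$ is a Leray solution with the given force $F$.

By (2.1), a fixed point argument in $C_tL^p\cap L^1_tC^1$ gives a maximal mild solution with this force and the stated blow-up criterion. It lies in a Prodi–Serrin class. Hence it equals $u$, satisfies the energy equality, and has the stated $H^2$ regularity [26]. The characteristics are then classical. ∎

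In particular, for $t<T_\varepsilon$,

$$
\int F\cdot g\,dx=-\int a\cdot g(X)\,dm,\qquad V=e^{-t/\varepsilon}v+k*u(\cdot,X).\tag{2.2}
$$

The initial layer of the particles is

$$
\psi(s,x,v)=e^{-s}(v-U_0(x))+\int_0^se^{r-s}\varphi(r,x)\,dr .
$$

**Lemma 2.** *We have $\|\varphi(s)\|_2+[\psi(s)]_2\le Ce^{-s/2}$ and*

$$
\partial_s\psi=\varphi-\psi,\qquad\partial_s\varphi=\mathbb P\int(\psi-\varphi)f_0\,dv,\qquad\int\varphi\,dx+\int\psi\,dm=0.\tag{2.3}
$$

*For the data of Theorem 2, $U_0$ is smooth, $\|\varphi(s)\|_{H^n}\le C_ne^{-s/2}$ for all $n$, and $|\psi|+|\nabla_x\psi|\le C\langle v\rangle e^{-s/2}$.*

*Proof.* The decay follows from $\mathcal B\ge1$, and the equation for $\psi$ is immediate. Put $\mu=\varphi+\mathbb P\int\psi f_0\,dv$. Then $\partial_s\mu=-\mu$, and $\mu(0)=\mathbb P(u_0+j_0)-\mathcal BU_0=0$. So $\mu=0$, which gives the other two identities.

If $\rho_0$ is smooth, then since $\rho_0\geq0$, any solution of $\partial_sg=-\mathcal Bg$ satisfies

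$$
\partial_s\|\partial^\alpha g\|_2\le-\|\partial^\alpha g\|_2+C\|g\|_{H^{|\alpha|-1}}\qquad(|\alpha|\ge1).
$$

By induction, $\|e^{-s\mathcal B}\|_{H^n\to H^n}\le C(1+s)^ne^{-s}$. So $\mathcal B^{-1}=\int_0^\infty e^{-s\mathcal B}ds$ is bounded on $H^n$, with a bound depending only on $\|\rho_0\|_{C^n}$. The remaining claims follow. ∎

From now on, constants do not depend on $\varepsilon$ or on the time $T$.

## 3. The density bound

For $T<T_\varepsilon$ define

$$
I_n=[n\varepsilon,(n+1)\varepsilon]\cap[0,T],\qquad g_n=\int_{I_n}\|\nabla u\|_\infty\,dt,\qquad\Lambda(T)=\Big(\sum_{n\ge0}g_n^2\Big)^{1/2}.
$$

The function $\Lambda$ is continuous and nondecreasing, with $\Lambda(0)=0$.

**Lemma 3.** *There is $\lambda_0=\lambda_0(d)>0$ with the following property. If $\Lambda(T)\le\lambda_0$, then for all $t\le T$ and all $v$, the map $x\mapsto X(t,x,v)$ is a diffeomorphism of $\mathbb T^d$. Its Jacobian matrix $J$ satisfies $\frac12\le\det J\le2$ and*

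$$
|\log\det J|\le C\Lambda(T)^2,\qquad|\det J-1|\le C\int_0^t|\nabla u(\tau,X(\tau))|\,d\tau.\tag{3.1}
$$

*Proof.* We have $\varepsilon J''+J'=\nabla u(t,X)J$, with $J(0)=\mathrm{Id}$ and $J'(0)=0$. While $J$ is invertible, $\beta=\varepsilon J'J^{-1}$ solves

$$
\beta'+\varepsilon^{-1}\beta=\nabla u(t,X)-\varepsilon^{-1}\beta^2,\qquad\beta(0)=0.\tag{3.2}
$$

In operator norm this gives $|\beta|\le h+k*|\beta|^2$, where $h=\varepsilon k*|\nabla u(\cdot,X)|$. On $I_n$ we have $h\le\sum_{l\le n}e^{1-(n-l)}g_l$. Therefore

$$
\sup h+\varepsilon^{-1/2}\|h\|_{L^2(0,T)}\le C\Lambda(T).
$$

Choose $\lambda_0$ so that $h\le1/8$. Then $|\beta|$ never reaches $1/4$, since $1/8+1/16<1/4$. So $J$ stays invertible, and Young's inequality gives $\|\beta\|_{L^r(0,t)}\le\frac43\|h\|_{L^r(0,t)}$ for $r=1,2$.

Now take the trace of (3.2). Since $\operatorname{div}u=0$, the linear source disappears, and $\operatorname{tr}\beta=-k*\operatorname{tr}(\beta^2)$. By Liouville's formula,

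$$
|\log\det J(t)|=\Big|\varepsilon^{-1}\int_0^t\operatorname{tr}\beta\Big|\le d\,\varepsilon^{-1}\int_0^t|\beta|^2 .
$$

The case $r=2$ gives the first bound in (3.1), and $\frac12\le\det J\le2$ for small $\lambda_0$. The case $r=1$, together with $|\beta|\le1/4$, gives the second.

Finally, $X(t,\cdot,v)$ is a local diffeomorphism of the torus, hence a covering map. It is homotopic to the identity, so it has one sheet. ∎

Call $T$ *admissible* if $T<T_\varepsilon$ and $\Lambda(T)\le\lambda_0$. For $t\le T$ admissible, change variables in $x$ for each fixed $v$. With (2.2) this gives

$$
\rho_\varepsilon\le2\|G\|_1,\qquad[g(X)]_r\le C\|g\|_r,\qquad\|F\|_r\le C[a]_r,\qquad[V]_r\le[v]_r+Ck*\|u\|_r\tag{3.3}
$$

for $2\le r\le4$; the bound on $F$ is by duality. In the same way, for each $v$,

$$
\|g(X(t,\cdot,v))\|_{L^2_x}\le2\|g\|_2,\qquad\|X(t,\cdot,v)-x\|_{L^2_x}\le\varepsilon|v|+Ct.\tag{3.4}
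$$

We also have a Poincaré inequality for the mixture. For $g\in H^1$ and $\zeta\in L^2(m)$,

$$
\|g\|_2+[\zeta]_2\le C\Big(\|\nabla g\|_2+[g(X)-\zeta]_2+\Big|\int g\,dx+\int\zeta\,dm\Big|\Big).\tag{3.5}
$$

Indeed, if $\bar g$ is the mean of $g$, the first two terms control $\|g-\bar g\|_2+[\zeta-\bar g]_2$. The last term then controls $(1+\int\rho_0)|\bar g|$.

Momentum is conserved, so $\mathcal E-E$ is constant and $\mathcal E'=-D$. Applying (3.5) to $(u-v_\infty,V-v_\infty)$ gives $\mathcal E\le CD$. **Thus (1.3) holds up to any admissible time.**

We estimate $\Lambda$ by Duhamel's formula on windows of length $\varepsilon$. With time norms over $(0,T)$, set

$$
\eta(T)=\varepsilon^\sigma\big(\|u_0\|_p+\|Su\|_{L^\infty L^p}\big)+\varepsilon^{1/2}\|\nabla Su\|_{L^2L^\infty}+\varepsilon^{\sigma+1/2}\|F\|_{L^2L^p}.
$$

**Lemma 4.** *Let $0<T_*\le\infty$. Suppose $\eta(T)\le\omega(\varepsilon)$ for every admissible $T\le T_*$, where $\omega(\varepsilon)\to0$. Then, for small $\varepsilon$, every finite $T\le T_*$ is admissible and $\Lambda(T)\le C\omega(\varepsilon)$.*

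*Proof.* Let $T\le T_*$ be admissible, and put $t_-=\max(t-\varepsilon,0)$. Then

$$
u(t)=e^{(t-t_-)\Delta}u(t_-)+\int_{t_-}^te^{(t-\tau)\Delta}\mathbb P(F-u\cdot\nabla u)\,d\tau .
$$

By (2.1), the continuous function $y(t)=\varepsilon^\sigma\sup_{[0,t]}\|u\|_p$ satisfies $y\le C\omega+Cy^2$ and $y(0)\le\omega$. So $y\le C\omega$ when $\omega$ is small.

Next take the gradient of the formula, apply (2.1), and integrate over $I_n$. With $I_{-1}=\emptyset$,

$$
g_n\le\ell_n+C\varepsilon^\sigma\int_{I_{n-1}\cup I_n}\|F\|_p\,dt+Cy(T)(g_{n-1}+g_n).
$$

Here $\ell_0=C\varepsilon^\sigma\|u_0\|_p$, and $\ell_n=\int_{I_{n-1}}\|\nabla Su\|_\infty dt$ for $n\ge1$. Taking $\ell^2$ norms and using Cauchy–Schwarz in time gives $\Lambda\le C\omega+C\omega\Lambda$.

Hence $\Lambda(T)\le C\omega\le\lambda_0/2$ for small $\varepsilon$. By continuity, every $T\le T_*$ with $T<T_\varepsilon$ is admissible. The bound on $y$ then excludes a finite $T_\varepsilon\le T_*$. ∎

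The force is controlled by the damped equation for the relative velocity.

**Lemma 5.** *Let $T$ be admissible and $t_1<T$. Let $W$ be a field that is $H^1$ in time with values in $C^1(\mathbb T^d)$. With time norms over $(t_1,T)$,*

$$
\varepsilon\|F\|_{L^2L^p}\le C\Big(\varepsilon^{1/2}[W(X)-V]_p(t_1)+\varepsilon\|\partial_tW\|_{L^2L^p}+\varepsilon\sup_t[V]_p\,\|\nabla W\|_{L^2L^\infty}+\|u-W\|_{L^2L^p}\Big).
$$

*Proof.* Let $b=W(t,X)-V$. Then $\varepsilon a=b+(u-W)(X)$ and

$$
b'+\varepsilon^{-1}b=(\partial_tW+V\cdot\nabla W)(X)-\varepsilon^{-1}(u-W)(X).
$$

Solve for $b$, and use $\|k\|_{L^1}=1$ and (3.3). ∎

## 4. Dissipation, compactness, and Theorem 3

**Lemma 6.** *Let $Q=\|u\|_4+[V]_4$. Up to any admissible time,*

$$
D'+c\big(\|\partial_tu\|_2^2+\|\nabla^2u\|_2^2\big)\le CQ^{8/(4-d)}D.\tag{4.1}
$$

*Proof.* We have $D=\|\nabla u\|_2^2+\varepsilon[a]_2^2$ and

$$
\varepsilon a'+a=(\partial_tu+V\cdot\nabla u)(X).
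$$

This identity holds in $L^2_{\rm loc}(L^2(m))$, by mollifying $u$ and using Lemma 1 and (3.3). Test the fluid equation with $\partial_tu$, and substitute the identity into (2.2):

$$
\tfrac12D'+\|\partial_tu\|_2^2+[a]_2^2=-\int(u\cdot\nabla u)\cdot\partial_tu\,dx+\int a\cdot(V\cdot\nabla u)(X)\,dm .
$$

The right side is at most $\frac12(\|\partial_tu\|_2^2+[a]_2^2)+CQ^2\|\nabla u\|_4^2$. The fluid equation also gives

$$
\|\nabla^2u\|_2\le C\big(\|\partial_tu\|_2+[a]_2+Q\|\nabla u\|_4\big).
$$

Conclude with $\|\nabla u\|_4\le C\|\nabla u\|_2^{1-d/4}\|\nabla^2u\|_2^{d/4}$ and Young's inequality. ∎

**Lemma 7.** *Let $\theta(t)=\min(t,1)$. Suppose that along a sequence $\varepsilon\to0$ the time $T$ is admissible, $E(0)$ and $\|G\|_1$ are bounded, and*

$$
\sup_{(0,T]}\theta D+\int_0^T\theta\|\partial_tu\|_2^2\,dt\le C .
$$

*Then, along a subsequence:*

* *$u_\varepsilon\to U$ in $C([\delta,T];L^2)$ for all $\delta>0$, and weakly in $L^2H^1$;*
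* *$\rho_\varepsilon(t)\rightharpoonup\rho(t)$ weakly-$*$ in $L^\infty$, and $f_\varepsilon(t)\rightharpoonup\rho(t)\delta_{v=U(t)}$, for each $t>0$.*

*The limit is a weak solution of (INS), with initial density $\lim\rho_\varepsilon(0)$ and initial momentum $\lim(u_\varepsilon+j_\varepsilon)(0)$, tested against divergence-free fields. If the hypothesis holds with $\theta\equiv1$, one may take $\delta=0$ and $t=0$.*

*Proof.* The convergence of $u_\varepsilon$ follows from the Rellich and Arzelà–Ascoli theorems. The densities are bounded, and they are weakly equicontinuous in time because $\|j_\varepsilon\|_2\le C[V]_2\le C$.

For $t>0$ we have $[u(X)-V]_2^2\le\varepsilon D\to0$. So we may replace $v$ by $u_\varepsilon(x)$ when integrating $f_\varepsilon(t)$ against a Lipschitz function or against $v\otimes v$. Since $u_\varepsilon(t)$ converges strongly in $L^2$, we obtain the limit of $f_\varepsilon(t)$, together with

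$$
j_\varepsilon\rightharpoonup\rho U,\qquad \int v\otimes v\,f_\varepsilon\,dv\rightharpoonup\rho U\otimes U .
$$

The energy bound and dominated convergence in time let us pass to the limit in (1.5) and in the continuity equation. ∎

**Proof of Theorem 3.** Take $p=4$, so that $\sigma=1/8$. Let $T$ be admissible, and put $y(t)=1+\sup_{[0,t]}D$. Then $y(0)\le C(M)$, and $Q^2\le Cy$ by (3.3). By (4.1),

$$
y(t)+c\int_0^t\big(\|\partial_tu\|_2^2+\|\nabla^2u\|_2^2\big)\le2y(0)+Cy(t)^4\int_0^tD .
$$

Also $\int_0^tD\le\min(ty(t),\mathcal E(0))$. By continuity, the left side is at most $C(M)$, provided $T\le T(M)$ or $\mathcal E(0)\le c(M)$.

The heat estimates give

$$
\|\nabla Su\|_\infty\le C\varepsilon^{-1/4}\|\nabla^2u\|_2,\qquad\|S\partial_tu\|_4\le C\varepsilon^{-3/8}\|\partial_tu\|_2,\qquad\|u-Su\|_4\le C\varepsilon^{5/8}\|\nabla^2u\|_2 .
$$

Lemma 5 with $W=Su$ and $t_1=0$ yields $\|F\|_{L^2L^4}\le C\varepsilon^{-1/2}$. Hence $\eta(T)\le C\varepsilon^{1/8}$. Apply Lemma 4, then Lemma 7 with $\theta\equiv1$. ∎

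## 5. Proof of Theorem 1

Here $d=2$ and $\sigma=\frac12-\frac1p\le\frac14$. In Steps 1–3, $T$ is admissible and all times lie in $[0,T]$.

**Step 1: short times.** Let $y(t)=\sup_{[0,t]}(\|u\|_p+[V]_p)$. Duhamel's formula from time $0$, with (2.1) and (3.3), gives for $t\le1$

$$
y(t)\le C_1+\frac{C_1}\varepsilon\int_0^ty+C_1t^\sigma y(t)^2 .
$$

As long as $C_1t^\sigma y\le\frac12$, Gronwall's lemma gives

$$
y(t)\le2C_1e^{2C_1t/\varepsilon}.\tag{5.1}
$$

Put $K_\varepsilon=\sigma|\log\varepsilon|/(8C_1)$ and $t_1=\varepsilon K_\varepsilon$. On $[0,t_1]$ the right side of (5.1) is at most $2C_1\varepsilon^{-\sigma/4}$, and $t_1^\sigma\varepsilon^{-\sigma/4}\to0$. So (5.1) holds up to $t_1$ for small $\varepsilon$.

Since $\|\nabla Su\|_\infty\le C\varepsilon^{\sigma-1}y$ and $\|F\|_p\le Cy/\varepsilon$, the interval $[0,t_1]$ contributes at most $CK_\varepsilon^{1/2}\varepsilon^{3\sigma/4}$ to $\eta(T)$.

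**Step 2: weighted dissipation.** Ladyzhenskaya's inequality gives $\|u\|_4^4\le C(1+D)$. By (3.3) and Jensen's inequality, $Q^4\le C(1+D+k*D)$. Multiply (4.1) by $\theta=\min(t,1)$:

$$
(\theta D)'+c\,\theta\big(\|\partial_tu\|_2^2+\|\nabla^2u\|_2^2\big)\le CD+C(D+k*D)\,\theta D .
$$

We have $\int_0^TD\le E(0)$, and therefore $\theta D\to0$ along some sequence $t\to0$. Gronwall's lemma gives

$$
\sup_{(0,T]}\theta D+\int_0^T\theta\big(\|\partial_tu\|_2^2+\|\nabla^2u\|_2^2\big)\,dt\le C.\tag{5.2}
$$

**Step 3: later times.** Suppose $T>t_1$, and take time norms over $(t_1,T)$. By (5.2),

$$
\varepsilon^{1/2}\|(\partial_tu,\nabla^2u)\|_{L^2L^2}\le CK_\varepsilon^{-1/2}.
$$

The inequality $\|g\|_p\le C\|g\|_2^{1-2\sigma}\|g\|_{H^1}^{2\sigma}$ gives $\|u(t)\|_p\le Ct_1^{-\sigma}$ for $t\ge t_1$. With Step 1 and (3.3),

$$
\varepsilon^\sigma\sup_{[0,T]}\big(\|u\|_p+[V]_p\big)\le CK_\varepsilon^{-\sigma}.
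$$

The same inequality for $\nabla u$, with $\|\nabla Su\|_\infty\le C\varepsilon^{-1/p}\|\nabla u\|_p$, gives

$$
\varepsilon^{1/2}\|\nabla Su\|_{L^2L^\infty}\le C\|\nabla u\|_{L^2L^2}^{1-2\sigma}\big(\varepsilon^{1/2}\|\nabla^2u\|_{L^2L^2}\big)^{2\sigma}\le CK_\varepsilon^{-\sigma}.
$$

Finally, $\|S\partial_tu\|_p\le C\varepsilon^{-\sigma}\|\partial_tu\|_2$ and $\|u-Su\|_p\le C\varepsilon^{1-\sigma}\|\nabla^2u\|_2$. So Lemma 5 with $W=Su$ gives

$$
\varepsilon^{\sigma+1/2}\|F\|_{L^2L^p}\le CK_\varepsilon^{-\sigma}.
$$

Altogether $\eta(T)\le C|\log\varepsilon|^{-\sigma}$. By Lemma 4, all times are admissible for small $\varepsilon$. This proves (1.3), and (3.1) shows that

$$
\det J\to1\quad\text{uniformly in }(t,x,v).\tag{5.3}
$$

Lemma 7 and a diagonal argument give a global limit $(\rho,U)$. Its initial momentum is $\mathbb P(u_0+j_0)=\mathbb P((1+\rho_0)U_0)$.

**Step 4: the initial layer.** Fix $K$, and let $s\le K$. Put $\tilde u(s)=u(\varepsilon s)$ and $\tilde V(s)=V(\varepsilon s)$. Define operators from $L^2(\mathbb T^2)$ to $L^2(m)$ by

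$$
\Theta_\varepsilon(s)g=g(X(\varepsilon s)),\qquad \Theta_0g=g(x).
$$

They are uniformly bounded by (3.3). We claim that $\Theta_\varepsilon(s)\to\Theta_0$ and $\Theta_\varepsilon(s)^*\to\Theta_0^*$ strongly.

For fixed $v$, consider $O_vg=g(X(\varepsilon s,\cdot,v))$ on $L^2(\mathbb T^2)$. It has norm at most $1+o(1)$ by (5.3). It tends strongly to the identity, by (3.4) and density of Lipschitz functions. Its adjoint therefore tends weakly to the identity with norm at most $1+o(1)$, hence strongly. Since $\Theta_\varepsilon^*\zeta=\int O_v^*(\zeta f_0)(\cdot,v)\,dv$, the claim follows by dominated convergence in $v$.

By Duhamel's formula and (5.1),

$$
\tilde u(s)=e^{\varepsilon s\Delta}u_0+\int_0^se^{\varepsilon(s-r)\Delta}\mathbb P\,\Theta_\varepsilon^*(\tilde V-\Theta_\varepsilon\tilde u)\,dr+O_{L^2}(C_K\varepsilon^\sigma),
$$

$$
\tilde V(s)=v+\int_0^s(\Theta_\varepsilon\tilde u-\tilde V)\,dr .
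$$

By (2.3), the pair $(U_0+\varphi,U_0+\psi)$ solves these equations with $\varepsilon=0$. Subtract the two systems. The claim, dominated convergence in $r$, and Gronwall's lemma give

$$
\sup_{s\le K}\big(\|\tilde u-U_0-\varphi\|_2+[\tilde V-U_0-\psi]_2\big)\to0.\tag{5.4}
$$

In particular, by Lemma 2,

$$
\lim_{K\to\infty}\lim_{\varepsilon\to0}E(K\varepsilon)=E_*:=\tfrac12\int(1+\rho_0)|U_0|^2 .
$$

Starting the energy identity at time $K\varepsilon$ and using lower semicontinuity gives the energy inequality for $(\rho,U)$, with initial energy $E_*$.

**Step 5: matching.** Let $\Phi(x)$ be smooth and divergence free. By (1.5) and the continuity equation,

$$
\int(u+j_\varepsilon)(t)\cdot\Phi=\int(1+\rho_0)U_0\cdot\Phi+O_\Phi(t),\qquad\int\rho_\varepsilon(t)|\Phi|^2=\int\rho_0|\Phi|^2+O_\Phi(t).
$$

Expand the squares and use that $E$ decreases. For $K\varepsilon\le t\le\delta$ we get

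$$
\|u-\Phi\|_2^2+[V-\Phi(X)]_2^2\le2\big(E(K\varepsilon)-E_*\big)+\int(1+\rho_0)|U_0-\Phi|^2+C_\Phi\delta .
$$

Choose $\Phi$ close to $U_0$. It follows that

$$
\limsup_{\varepsilon\to0}\sup_{K\varepsilon\le t\le\delta}\|u(t)-U_0\|_2\to0\qquad\text{as }K\to\infty,\ \delta\to0.\tag{5.5}
$$

Hence $U(t)\to U_0$ in $L^2$ as $t\to0$. The uniform convergence of $u-U-\varphi(t/\varepsilon)$ now follows from (5.4) on $[0,K\varepsilon]$, from (5.5) on $[K\varepsilon,\delta]$, from Lemma 7 on $[\delta,T]$, and from (1.3) on $[T,\infty)$.

**Step 6: strong convergence of the density.** Define $\gamma_\varepsilon(t,X(t,x,v),v)=f_0(x,v)/\det J$. Then $0\le\gamma_\varepsilon\le2G$ and $\rho_\varepsilon=\int\gamma_\varepsilon\,dv$. By (5.3), $\|\gamma_\varepsilon(t)\|_{L^2}\to\|f_0\|_{L^2}$. For a test function $\chi(y,v)$,

$$
\frac d{dt}\iint\chi\gamma_\varepsilon=\iint u\cdot\nabla_y\chi\;\gamma_\varepsilon+O\big(\sqrt{\varepsilon D}\big).
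$$

Along a further subsequence, $\gamma_\varepsilon(t)\rightharpoonup\gamma(t)$ for all $t$, where $\partial_t\gamma+U\cdot\nabla_y\gamma=0$ and $\gamma(0)=f_0$. Since $U\in L^2_{\rm loc}H^1$ is divergence free, [10] gives $\|\gamma(t)\|_{L^2}=\|f_0\|_{L^2}$. So the convergence is strong in $L^2$. By the majorant $2G$, $\rho_\varepsilon(t)\to\rho(t)$ in $L^1$, and hence in every $L^r$ with $r<\infty$. ∎

## 6. Proof of Theorem 2

Take $p=4$ and $G=C\langle v\rangle^{-q}$. Let $A=\partial_tU+U\cdot\nabla U$. For some $\kappa>0$ and all $t\in I$,

$$
\|U\|_\infty\le C,\qquad\|\nabla U\|_\infty+\|\partial_tU\|_\infty+\|A\|_{W^{1,\infty}}+\|\partial_tA\|_\infty\le Ce^{-2\kappa t}.\tag{6.1}
$$

This is clear if $I$ is compact. For $I=[0,\infty)$ it is Lemma 8 below. Let $Y(t,x)$ be the flow of $U$, so that $\rho(t)=Y(t)_\#m$. In Steps 1–4, $T\in I$ is admissible and $t\le T$.

**Step 1: relative energy.** Put $s=t/\varepsilon$, and evaluate $\varphi$ and $\psi$ at $s$. Define

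$$
\bar u=U+\varphi,\qquad w=u-\bar u,\qquad z=V-U(X)+\varepsilon A(X)-\psi(x,v).
$$

Then $w(0)=0$ and $z(0)=\varepsilon A(0,x)$. By the definition of $a$,

$$
a=\frac{w(X)-z}\varepsilon+A(X)+\frac{\varphi(x)-\psi}\varepsilon+r_0,\qquad r_0=\frac{\varphi(X)-\varphi(x)}\varepsilon.\tag{6.2}
$$

Using (2.3), we obtain

$$
z'=\frac{w(X)-z}\varepsilon+r_0+r_1,\qquad r_1=-\big(z-\varepsilon A(X)+\psi\big)\cdot\nabla U(X)+\varepsilon(\partial_tA+V\cdot\nabla A)(X).
$$

By (INS) and (2.3), up to a gradient,

$$
\partial_tw+u\cdot\nabla w+w\cdot\nabla\bar u-\Delta w=F+\rho A+\frac1\varepsilon\int(\varphi-\psi)f_0\,dv-R,
$$

where $R=U\cdot\nabla\varphi+\varphi\cdot\nabla\bar u-\Delta\varphi$. Set

$$
H=\|w\|_2^2+[z]_2^2,\qquad\mathcal D=\|\nabla w\|_2^2+\varepsilon^{-1}[w(X)-z]_2^2,\qquad N(t)^2=\sup_{[0,t]}H+\int_0^t\mathcal D .
$$

Test the two equations with $z$ and $w$, and use (2.2) and (6.2). This gives $\frac12H'+\mathcal D=\mathcal I_1+\mathcal I_2+\mathcal I_3$, where

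$$
\begin{aligned}
\mathcal I_1&=-\int(w\cdot\nabla\bar u+R)\cdot w\,dx+\int\big(r_0\cdot(z-w(X))+r_1\cdot z\big)\,dm,\\
\mathcal I_2&=\int\big((A\cdot w)(Y)-(A\cdot w)(X)\big)\,dm,\\
\mathcal I_3&=\varepsilon^{-1}\int(\varphi(x)-\psi)\cdot(w(x)-w(X))\,dm .
\end{aligned}
$$

**Step 2: the three terms.** The energy bound gives $[V]_2\le C$ and $[X-x]_2\le Ct$. By Lemma 2 and (6.1),

$$
\|R\|_2+[r_0]_2\le Ce^{-s/4},\qquad[r_1]_2\le Ce^{-\kappa t}(\varepsilon+N)+Ce^{-s/2}.
$$

Hence

$$
|\mathcal I_1|\le Ce^{-\kappa t}(\varepsilon+N)^2+Ce^{-s/4}(N+N^2).
$$

For $\mathcal I_2$, note that $(X-Y)'=U(X)-U(Y)+z-\varepsilon A(X)+\psi$. Since $\nabla U\in L^1(I;L^\infty)$,

$$
[X-Y]_2\le C\Big(\varepsilon+\int_0^t[z]_2\Big)\le C(\varepsilon+tN).\tag{6.3}
$$

For $g\in H^1$ and $x,y$ outside a null set, $|g(x)-g(y)|\le C|x-y|\,(\mathsf M\nabla g(x)+\mathsf M\nabla g(y))$, where $\mathsf M$ is the maximal operator. Both $X_\#m$ and $Y_\#m$ have bounded densities, and $\mathsf M$ is bounded on $L^2$. So

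$$
|\mathcal I_2|\le C[X-Y]_2\|\nabla(A\cdot w)\|_2\le\tfrac12\|\nabla w\|_2^2+Ce^{-\kappa t}(\varepsilon+N)^2 .
$$

For $\mathcal I_3$, let $g=(\varphi-\psi)f_0$. Then $|g|+|\nabla_xg|\le Ce^{-s/2}\langle v\rangle^{1-q}$. For each $v$, Lemma 3 allows the substitution $y=X(t,x,v)$ in $\int g(y,v)\cdot w(y)\,dy$. This gives

$$
\mathcal I_3=\varepsilon^{-1}\iint\big(g(X,v)\det J-g(x,v)\big)\cdot w(X)\,dx\,dv .
$$

By (3.1) and (3.4),

$$
\|X-x\|_{L^2_x}+\|\det J-1\|_{L^2_x}\le\varepsilon|v|+Ct+C\int_0^t\|\nabla u\|_2\le\varepsilon|v|+Ct+C\sqrt t\,N .
$$

Apply Cauchy–Schwarz in $x$, then integrate in $v$:

$$
|\mathcal I_3|\le Ce^{-s/4}\big(N+\varepsilon^{-1/2}N^2\big).
$$

Together these bounds give

$$
H'+\mathcal D\le Ce^{-\kappa t}(\varepsilon+N)^2+Ce^{-t/4\varepsilon}\big(N+\varepsilon^{-1/2}N^2\big).\tag{6.4}
$$

**Step 3: the error estimates.** Since $N$ is nondecreasing, integrating (6.4) gives

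$$
N(t)^2\le C\varepsilon^2+C\int_0^te^{-\kappa\tau}N(\tau)^2d\tau+C\varepsilon N(t)+C\sqrt\varepsilon\,N(t)^2 .
$$

For small $\varepsilon$, Young's inequality and Gronwall's lemma yield $N\le C\varepsilon$.

By (1.2), the two systems have the same total momentum: $\int u\,dx+\int V\,dm=\int U\,dx+\int U(Y)\,dm$. With the last identity in (2.3), this gives

$$
\int w\,dx+\int z\,dm=\int\big(U(Y)-U(X)+\varepsilon A(X)\big)\,dm=O(\varepsilon e^{-\kappa t}).
$$

So (3.5) gives $H\le C\mathcal D+C\varepsilon^2e^{-\kappa t}$. Insert this and $N\le C\varepsilon$ into (6.4). For some $0<\kappa_1<\min(\kappa,1/8)$,

$$
H'+\kappa_1H\le C\varepsilon^2e^{-\kappa t}+C\varepsilon e^{-t/4\varepsilon}.
$$

Therefore, using also (6.3),

$$
H(t)\le C\varepsilon^2e^{-\kappa_1t},\qquad\|w\|_{L^2(0,T;H^1)}\le C\varepsilon,\qquad[X-Y]_2\le C\varepsilon.\tag{6.5}
$$

Coupling $(X,V)$ with $(Y,U(Y))$ gives the Wasserstein bounds of the theorem on $[0,T]$.

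**Step 4: every time is admissible.** By (6.1), (6.5) and Lemma 2,

$$
\|Su\|_4\le C+C\varepsilon^{-d/8}\|w\|_2\le C,\qquad\|\nabla Su\|_{L^2L^\infty}\le C+C\varepsilon^{-d/4}\|\nabla w\|_{L^2L^2}\le C .
$$

By (3.3), $[V]_4\le C+C\varepsilon^{-1/2}\|w\|_{L^2L^4}\le C$. Also $\|u-U\|_{L^2L^4}\le C\sqrt\varepsilon$. Lemma 5 with $W=U$ and $t_1=0$ then gives $\|F\|_{L^2L^4}\le C\varepsilon^{-1/2}$.

Hence $\eta(T)\le C\varepsilon^\sigma$. By Lemma 4, every $T\in I$ is admissible for small $\varepsilon$. This proves the regularity, (1.3) and the upper bounds.

**Step 5: optimality.** Let $e_\varepsilon$ denote the supremum in (1.4). The function $|v-U(t,x)|$ is uniformly Lipschitz and vanishes on the graph of $U$. So $[V-U(X)]_2\le Ce_\varepsilon$ on $(t_1,t_2)$. By (3.3), $\|F\|_2\le Ce_\varepsilon/\varepsilon$ there.

On the other hand, the convergence already proved gives, in distributions,

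$$
-F=\partial_tj_\varepsilon+\operatorname{div}\int v\otimes v\,f\,dv\ \longrightarrow\ \partial_t(\rho U)+\operatorname{div}(\rho U\otimes U)=\rho A .
$$

Thus $\|\rho A\|_{L^\infty(t_1,t_2;L^2)}\le C\liminf e_\varepsilon/\varepsilon$, which is (1.4). ∎

It remains to check (6.1) for global solutions.

**Lemma 8.** *Every global smooth solution of (INS) on $\mathbb T^d$, $d\le3$, with $\rho\ge0$ satisfies (6.1).*

*Proof.* Put $\varrho=1+\rho$, which is bounded above and below. After a Galilean transformation, $\int\varrho U=0$, so $\|U\|_2\le C\|\nabla U\|_2$. Write $g\in\mathcal L^rZ$ if $e^{\kappa t}g\in L^r(0,\infty;Z)$ for some $\kappa>0$. It suffices to show that $U,U_t,U_{tt}\in\mathcal L^\infty H^n$ for all $n$.

Testing the equation with $U_t$ and using the Stokes estimate gives

$$
\tfrac d{dt}\|\nabla U\|_2^2+c\big(\|U_t\|_2^2+\|U\|_{H^2}^2\big)\le C\|\nabla U\|_2^6 .
$$

By the energy identity, $\|\nabla U\|_2^2$ is integrable, so it is small at some time. Hence $U\in\mathcal L^\infty H^1\cap\mathcal L^2H^2$ and $U_t\in\mathcal L^2L^2$.

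Differentiate the equation in time and test with $U_t$:

$$
\tfrac12\tfrac d{dt}\int\varrho|U_t|^2+\|\nabla U_t\|_2^2=-\int\varrho U\cdot\nabla(A\cdot U_t)-\int\varrho(U_t\cdot\nabla U)\cdot U_t .
$$

Since $U$ is bounded in $H^1$, the Hölder and Sobolev inequalities bound the right side by $C\|U\|_{H^2}(1+\|U_t\|_2)\|U_t\|_{H^1}$. Gronwall's lemma gives $U_t\in\mathcal L^\infty L^2\cap\mathcal L^2H^1$. Stokes estimates then give $U\in\mathcal L^\infty H^2\cap\mathcal L^2W^{2,6}$. So $\nabla U\in L^1L^\infty$, and $\nabla\varrho$ is bounded.

We now prove by induction that

$$
U\in\mathcal L^\infty H^{n+1}\cap\mathcal L^2H^{n+2},\qquad U_t\in\mathcal L^2H^n .
$$

The case $n=0$ is done. For $|\alpha|=n$, apply $\partial^\alpha$ to the equation and test with $\partial^\alpha U_t$. With the Stokes and Poincaré inequalities, this reduces the claim to

$$
[\partial^\alpha,\varrho]U_t+\partial^\alpha(\varrho U\cdot\nabla U)\in\mathcal L^2L^2 .
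$$

For $n=1$ this follows from the bounds above. For $n\ge2$, the induction hypothesis gives $U\in L^1H^{n+1}$, so the transport equation gives $\varrho\in L^\infty H^{n+1}$. The expression is then bounded in $L^2$ by $C\|U_t\|_{H^{n-1}}+C\|U\|_{H^n}\|U\|_{H^{n+1}}$, as required.

Finally,

$$
\mathbb P(\varrho U_t)=\Delta U-\mathbb P(\varrho U\cdot\nabla U),\qquad\mathbb P(\varrho U_{tt})=\Delta U_t-\mathbb P\big(\varrho_tA+\varrho\,\partial_t(U\cdot\nabla U)\big).
$$

By the proof of Lemma 2, the inverse of $w\mapsto\mathbb P(\varrho w)$ is bounded on each $H^n$, uniformly in time. This gives the decay of $U_t$ and $U_{tt}$. ∎
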